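\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{CP^2}
\newcommand{\CPb}{\overline{CP}{}^2}
\newcommand{\udef}{\operatorname{udef}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Kotschick's invariant for arbitrary groups]{Kotschick's invariant of 4-manifolds with arbitrary fundamental groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finitely presented group, and let $p(G)$ be Kotschick's invariant, the least value of $\chi(X)-|\sigma(X)|$ over closed oriented topological 4-manifolds $X$ with fundamental group $G$. With no restriction on $G$, we give an exact formula for $p(G)$ in terms of intersection forms and unitary representations. We deduce that $p(G*H)=p(G)+p(H)-2$ always holds. When $H_4(G)=0$, the formula identifies $p(G)$ with a unitary version of the deficiency of $G$.
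\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, groups are finitely presented and 4-manifolds are topological. Closed 4-manifolds are connected and oriented. We write $\chi$, $\sigma$ and $\beta_i$ for the Euler characteristic, the signature and the real Betti numbers, and $b^-(X)$ for the negative index of the intersection form of $X$. Homology has integer coefficients unless stated otherwise. A \emph{unitary representation} is an action by linear isometries on a real Hilbert space of any dimension. Complex Hilbert spaces would lead to the same invariants.

Hausmann and Weinberger \cite{HW} defined in 1985
$$\chi_4(G)=\min\{\chi(X)\ |\ X\text{ is a closed 4-manifold},\ \pi_1(X)\cong G\},$$
and Kotschick \cite{Ko} defined in 1994
$$p(G)=\min\{\chi(X)-|\sigma(X)|\ |\ X\text{ is a closed 4-manifold},\ \pi_1(X)\cong G\}.$$
An isomorphism $\pi_1(X)\cong G$ carries the fundamental class of $X$ to an element $\alpha\in H_4(G)$. We then say that $X$ \emph{represents} $(G,\alpha)$. Every pair is represented \cite[Section 2]{KL}. Following Kirk and Livingston, we let $p(G,\alpha)$ be the least value of $\chi(X)-\sigma(X)$ over all representatives. Since orientations can be reversed,
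\begin{equation}\label{1.1}
p(G)=\min_{\alpha\in H_4(G)}p(G,\alpha).
\end{equation}

The following theorem collects the known results closest to ours. Here $\operatorname{def}(G)$ is the deficiency of $G$.

\medskip
{\bf Theorem 1.0.} {\it
(1) $2-2\beta_1(G)\le p(G)\le\chi_4(G)\le 2-2\operatorname{def}(G)$, \cite{HW,Ko}.

(2) If $\beta_4(G)=0$, then $p(G)\ge 2-2\beta_1(G)+2\beta_2(G)$, \cite[Theorem 4.2]{Ko}.

(3) If $G$ is the group of a compact orientable 3-manifold, then $p(G)$ and $\chi_4(G)$ both equal the bound in (2), \cite{SW}; see \cite{Ko,Hi,KL} for earlier cases.

(4) For all large $|\sigma|$, a pair $(\chi,\sigma)$ is realized by a closed 4-manifold with group $G$ if and only if $\chi\equiv\sigma\pmod 2$ and $\chi-|\sigma|\ge p(G)$, \cite[Section 3]{KL}.}
\medskip

By (4), $p(G)$ solves the geography problem for $G$ at all but finitely many signatures. Sun and Wang obtain (3) by matching an explicit construction with a bound from Betti numbers, which is additive over the prime decomposition. For general groups such bounds are far from sharp (Example \ref{example}). Manifolds of large signature are also hard to construct, as Kirk and Livingston stress. Adem and Hambleton \cite{AH} use Freedman's theory to build 4-manifolds with finite fundamental group from algebraic data. That theory needs a good fundamental group, and according to the recent preprint \cite{OA} no group containing a nonabelian free group is good.

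In this paper we determine $p(G,\alpha)$ for every $G$ and every $\alpha$.

Give $\Q G$ the involution $\bar g=g^{-1}$, and write $A^*$ for the conjugate transpose of a matrix $A$. A hermitian $k\times k$ matrix $\Gamma$ over $\Q G$ is \emph{negative} if
$$\langle\Gamma\xi,\xi\rangle<0\quad\text{for every unitary representation $V$ and every }0\ne\xi\in V^k.$$
Equivalently, $\Gamma$ is negative and invertible over the full group $C^*$-algebra. We call $\Gamma$ \emph{positive} if $-\Gamma$ is negative.

Let $\lambda$ be the $\Z G$-valued intersection form on $\pi_2(X)$, where $G=\pi_1(X)$. Let $\nu_0(X)$ be the largest $k$ for which there are $x_1,\dots,x_k\in\pi_2(X)$ whose Gram matrix $(\lambda(x_i,x_j))$ is negative. Put
\begin{equation}\label{1.2}
\nu(X)=\max_{l\ge0}\ \big(\nu_0(X\#\,l\CPb)-l\big).
\end{equation}
This integer lies between $0$ and $b^-(X)$, and it depends only on the hermitian module $(\pi_2(X)\otimes\Q,\lambda)$.

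Our main result says that $p(G,\alpha)$ can be read off from any one representative, however inefficient that representative is.

\begin{theorem}\label{main1}
Let $G$ be a finitely presented group, let $\alpha\in H_4(G)$, and let $X$ be any closed 4-manifold representing $(G,\alpha)$. Then
$$p(G,\alpha)=\chi(X)-\sigma(X)-2\nu(X).$$
If $X$ is spin, then $p(G,\alpha)$ is attained by a spin manifold.
\end{theorem}

Connected sums show that $p(G*H)\le p(G)+p(H)-2$. The analogous inequality for the deficiency can be strict \cite{HLM}. The second result is a Grushko theorem for $p$.

\begin{theorem}\label{main2}
For all finitely presented groups $G$ and $H$,
$$p(G*H)=p(G)+p(H)-2.$$
More precisely, $p(G*H,\alpha+\alpha')=p(G,\alpha)+p(H,\alpha')-2$ for all $\alpha\in H_4(G)$ and $\alpha'\in H_4(H)$.
\end{theorem}

For $\alpha=0$ the answer can be stated without any manifold. Write $G=F_n/R$ with $F_n$ free of rank $n$, and let $R_{ab}=R/[R,R]$ be the relation module. We say that $r_1,\dots,r_t\in R_{ab}$ \emph{generate unitarily} if every $G$-homomorphism from $R_{ab}$ to a unitary representation that vanishes on all $r_i$ is zero. The \emph{unitary deficiency} $\udef(G)$ is the maximum of $n-t$ over all such choices. Clearly $\udef(G)\ge\operatorname{def}(G)$.

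\begin{theorem}\label{main3}
For every finitely presented group $G$,
$$p(G,0)=2-2\udef(G),$$
and this value is attained by a spin manifold. In particular $p(G)\le2-2\udef(G)$, with equality if $H_4(G)=0$.
\end{theorem}

Recall that $G$ is of type $FL$ if $\Z$ has a finite resolution by finitely generated free $\Z G$-modules.

\begin{corollary}\label{cor}
Let $G$ be finitely presented.

(1) If $G$ is of type $FL$ and has cohomological dimension at most $2$, then $p(G)=2\chi(G)$.

(2) If $G$ is a 3-dimensional Poincar\'e duality group of type $FL$, then $p(G)=2$.

(3) If $\beta_1(G)=0$ and $H^2(G;V)=0$ for every unitary representation $V$, then $G$ is the fundamental group of a closed spin 4-manifold with definite intersection form. This applies to every subgroup of finite index in $SL_n(\Z)$, $n\ge4$.
\end{corollary}

In (1) we do not assume that $G$ has a 2-dimensional classifying space, and in (2) we do not assume that it is a 3-manifold group.

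\begin{remark}
(1) Theorem \ref{main2} gives $\chi_4(G*H)\ge p(G)+p(H)-2$. So the class of groups with $\chi_4=p$ is closed under free products, and $\chi_4-2$ is additive on it.

(2) We do not bound the signature of the minimizing manifolds, so we do not determine $\chi_4$ in general. We also make no claim in the smooth category. The smooth and topological versions of $\chi_4$ are known to differ \cite{ME}.
\end{remark}

The upper bound rests on a description of positive matrices by sums of squares. This is a known Positivstellensatz (see \cite{Sch}, and \cite{Oz} for its use with property (T)). We combine it with the standard moves of tubing, capping and blowing up \cite{FQ} to place negative classes inside simply connected submanifolds. Freedman's theorem is then needed only for the trivial group. The proof of Theorem \ref{main2} is in the spirit of Bergman's work on coproducts of rings \cite{Be}, and its separation step resembles the decomposition of sparse positive matrices in \cite{AHMR}.

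Section \ref{upper} contains the construction, Section \ref{lower} the obstructions, and Section \ref{proofs} the proofs of the results above.

\section{An upper bound of $p(G,\alpha)$}\label{upper}

We begin with the facts about 4-manifolds that will be used. Let $*\CP$ be the nonsmoothable manifold homotopy equivalent to $\CP$.

\begin{lemma}\label{standard}
Let $X$, $X_1$ and $X_2$ be closed 4-manifolds.

(i) $\pi_2(X_1\#X_2)$ is the orthogonal sum of the hermitian modules induced from $\pi_2(X_1)$ and $\pi_2(X_2)$.

(ii) The complement of a point in $X$ is smoothable. After connected sum with copies of $S^2\times S^2$ and at most one $*\CP$, so is $X$, \cite[Sections 8.2 and 8.6]{FQ}.

(iii) Two smooth manifolds representing $(G,\alpha)$ become diffeomorphic, preserving orientation, after connected sums with copies of $\CP$ and $\CPb$, \cite{Kr}; see also \cite[Section 3]{KL}.

(iv) Let $N$ be a compact simply connected 4-manifold, possibly with boundary. If $u,v\in H_2(N)$ satisfy $u\cdot u=v\cdot v=0$ and $u\cdot v=1$, then the interior of $N$ has a connected summand $S^2\times S^2$, \cite{Fr,FQ}; see \cite[Section 2.1]{PRT}.
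\end{lemma}

Our convention is $\lambda(ax,by)=a\lambda(x,y)\bar b$. Tuples in $\pi_2(X)$ and in $V$ are column vectors. Thus if $x$ has Gram matrix $\Gamma$, then $Ax$ has Gram matrix $A\Gamma A^*$. A tuple is \emph{negative} if its Gram matrix is. Since denominators can be cleared, we may use tuples in $\pi_2(X)\otimes\Q$ to compute $\nu_0(X)$.

\begin{lemma}\label{nu}
The sequence in (\ref{1.2}) is nondecreasing, and $0\le\nu(X)\le b^-(X)$. Moreover:

(1) If $P$ is closed, simply connected and positive definite, then $\nu_0(X\#P)=\nu_0(X)$ and $\nu(X\#P)=\nu(X)$.

(2) $\nu_0(X\#(S^2\times S^2))=\nu_0(X\#\CPb)$, and both manifolds have $\nu$ equal to $\nu(X)+1$.
\end{lemma}

\begin{proof}
Appending the generator of $H_2(\CPb)$ to a negative tuple gives a negative tuple, so the sequence is nondecreasing. The trivial representation shows that $\nu_0\le b^-$. Hence the sequence is bounded by $b^-(X)$ and is eventually constant. This gives $\nu(X\#\CPb)=\nu(X)+1$.

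Projecting a tuple from $\pi_2(X\#P)$ to $\pi_2(X)$ changes its Gram matrix by subtracting a matrix that is nonnegative in every unitary representation. This proves (1). The rest of (2) follows, because $S^2\times S^2$ and $\CP\#\CPb$ have rationally isometric forms.
\end{proof}

Let $\mathcal H_k$ be the $\Q$-vector space of hermitian $k\times k$ matrices over $\Q G$. Let $\Sigma_k\subset\mathcal H_k$ consist of the matrices $A^*A$, where $A$ has $k$ columns and any number of rows. It is closed under addition, and therefore under multiplication by positive rationals. A \emph{state} is a $\Q$-linear map $\phi:\mathcal H_k\to\R$ with $\phi(I)=1$ and $\phi\ge0$ on $\Sigma_k$. The next lemma is standard, and we include its proof for completeness.

\begin{lemma}\label{states}
(1) For each $\Gamma\in\mathcal H_k$, we have $tI-\Gamma\in\Sigma_k$ for all large $t\in\Q$.

(2) The states are exactly the maps $\Gamma\mapsto\langle\Gamma\xi,\xi\rangle$, where $V$ is a unitary representation and $\xi\in V^k$ is a unit vector. One may take $V$ separable. The states form a convex set which is compact under pointwise convergence.

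(3) If $\Gamma$ is positive, then $\Gamma=\epsilon I+A^*A$ for some rational $\epsilon>0$ and some matrix $A$ over $\Q G$.
\end{lemma}

\begin{proof}
(1) Let $e_1,\dots,e_k$ be the standard row vectors. The space $\mathcal H_k$ is spanned by the matrices $M=e_i^*ge_j+e_j^*g^{-1}e_i$. We have
$$2I\pm M=(e_i\pm ge_j)^*(e_i\pm ge_j)+(2I-e_i^*e_i-e_j^*e_j)\in\Sigma_k.$$

(2) The given maps are states. Conversely, let $\phi$ be a state. The formula $\langle a,b\rangle=\frac12\phi(a^*b+b^*a)$ defines a $G$-invariant positive semidefinite form on the row vectors $(\Q G)^k$. Extend it to $(\R G)^k$, divide by the null space and complete. The images $\xi_i$ of the $e_i$ satisfy $\langle\Gamma\xi,\xi\rangle=\phi(\Gamma)$. The set of states is closed and convex, and it is pointwise bounded by (1).

(3) The function $\rho(M)=\inf\{t\in\Q\ |\ tI-M\in\Sigma_k\}$ is finite and sublinear, and $\rho(\pm I)=\pm1$. By the Hahn--Banach theorem there is a $\Q$-linear $\phi\le\rho$ with $\phi(-\Gamma)=\rho(-\Gamma)$. Such a $\phi$ is a state, so $\phi(\Gamma)>0$ by (2). Thus $\rho(-\Gamma)<0$, which is the assertion.
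\end{proof}

From now on, $P$ is either $\CP$ or Freedman's closed simply connected manifold with positive definite form $E_8$. Put $s=1$ in the first case and $s=2$ in the second. In both cases $P$ has a smooth simply connected open subset carrying $H_2(P)$, namely $\CP$ itself or the $E_8$-plumbing. This subset contains two embedded spheres $S$ and $S'$, each of square $s$, which meet transversely in a single point. We orient them so that $S\cdot S'=1$.

\begin{proposition}\label{split}
Let $X$ be a closed 4-manifold. The following are equivalent.

(a) $k\le\nu_0(X)$.

(b) $X\#nP\cong Y\#k(S^2\times S^2)$ for some $n$ and some closed 4-manifold $Y$.
\end{proposition}

\begin{proof}
Lemma \ref{nu} shows that (b) implies (a). Assume (a), and let $x$ be a negative $k$-tuple with Gram matrix $\Gamma$. Smooth the complement of a point in $X$, and form all connected sums inside the smooth parts. The surfaces below lie in the resulting smooth open subset, which carries $\pi_1$ and $\pi_2$. We continue to write $X$ for the manifold as copies of $P$ are added.

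\smallskip
{\it Step 1: a scalar Gram matrix.} By Lemma \ref{states} (3), $-\Gamma/s=\epsilon I+A^*A$, where $A$ has $l$ rows, say. Choose a positive integer $L$ such that $LA$ has entries in $\Z G$ and $c=L^2s\epsilon$ is an even integer larger than $2$. Add $l$ copies of $P$, and let $e$ be the $l$-tuple of their spheres $S$. Then $y=Lx+LA^*e$ has Gram matrix
$$L^2\Gamma+sL^2A^*A=-cI.$$

{\it Step 2: embedded surfaces.} Represent $y_1,\dots,y_k$ by generically immersed spheres. Recall that $\lambda(y_i,y_i)=\mu_i+\bar\mu_i+n_i$, where $\mu_i\in\Z G/\langle g-g^{-1}\rangle$ counts double points and $n_i$ is the normal Euler number. The map $\mu\mapsto\mu+\bar\mu$ is injective on this quotient. So after adding local double points we have $\mu_i=0$. Also $\lambda(y_i,y_j)=0$ for $i\ne j$. Hence all double points fall into pairs of opposite signs with null-homotopic Whitney circles. Choose the Whitney arcs to be embedded and disjoint on the spheres.

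For each pair, remove two small discs from one sheet and insert a tube running along the Whitney arc of the other sheet. We obtain disjoint embedded connected oriented surfaces $F_1,\dots,F_k$ with $F_i\cdot F_i=-c$. The group $\pi_1(F_i)$ is normally generated by meridians of the tubes and by loops homotopic in $X$ to Whitney circles. Therefore $\pi_1(F_i)\to G$ is trivial.

\smallskip
{\it Step 3: simply connected neighbourhoods.} For each $i$, add one copy of $P$ and replace $F_i$ by its connected sum with the sphere $S$ of this copy. Now $F_i\cdot F_i=-ms$, where $m=(c-s)/s$ is a positive integer. The sphere $S'$ of this copy meets $F_i$ once and misses the other surfaces. So all meridians are null-homotopic in the exterior $E$ of $\bigcup F_i$, and $\pi_1(E)\to G$ is an isomorphism.

Let $T_i$ be the closed tubular neighbourhood of $F_i$. Choose disjoint simple closed curves in $\partial T_i$ which normally generate $\pi_1(T_i)$. They are null-homotopic in $X$, hence in $E$. So they bound generically immersed discs in $E$.

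We remove each double point of this family of discs as follows. Take small balls $B$ around the double point and $B'\subset P$ around $S\cap S'$. The discs meet $\partial B$ in a Hopf link, and $S\cup S'$ meets $\partial B'$ in a Hopf link. Some orientation-reversing diffeomorphism $\partial B'\to\partial B$ matches these two unoriented links. Using it to form a connected sum with $P$ replaces the two crossing sheets by the disjoint discs $S\setminus\operatorname{int}B'$ and $S'\setminus\operatorname{int}B'$. This changes the framings of the discs, which play no role. It does not change the $T_i$.

The discs are now disjoint and embedded. Let $N_i$ be the union of $T_i$ with thin neighbourhoods of the discs attached to it. The $N_i$ are disjoint compact simply connected submanifolds, and $N_i$ contains the class $[F_i]$ of square $-ms$.

\smallskip
{\it Step 4: splitting.} Add $m+1$ copies of $P$ inside $N_i$, with spheres $S_j$ and $S_j'$. Put
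$$u=[F_i]+[S_1]+\dots+[S_m],\qquad
w=\begin{cases}[S_1]+[S_{m+1}]&\text{if }s=1,\\ [S_1']&\text{if }s=2.\end{cases}$$
Then $u\cdot u=0$, $u\cdot w=1$ and $w\cdot w=2$. So $u$ and $v=w-u$ satisfy the hypothesis of Lemma \ref{standard} (iv). Each enlarged $N_i$ therefore has a summand $S^2\times S^2$, and (b) follows.
\end{proof}

\section{Obstructions for lower bounds of $p(G,\alpha)$}\label{lower}

This section has three results. The first shows that the construction above cannot be improved. The second is the main step towards Theorem \ref{main2}. The third is Kotschick's bound, Theorem 1.0 (2), with twisted coefficients.

\begin{proposition}\label{invariant}
The number $\Phi(X)=\chi(X)-\sigma(X)-2\nu(X)$ is the same for all manifolds $X$ representing $(G,\alpha)$. Consequently $p(G,\alpha)\ge\Phi(X)$.
\end{proposition}

\begin{proof}
By Lemma \ref{nu}, $\Phi$ is unchanged by connected sum with $\CP$, $*\CP$, $\CPb$ or $S^2\times S^2$. The first claim follows from Lemma \ref{standard} (ii) and (iii). The second holds because $\nu\ge0$.
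\end{proof}

\begin{proposition}\label{additive}
For all closed 4-manifolds $X_1$ and $X_2$,
$$\nu(X_1\#X_2)=\nu(X_1)+\nu(X_2).$$
\end{proposition}

\begin{proof}
Let $G=\pi_1(X_1)$ and $H=\pi_1(X_2)$. Negative tuples for the two summands together form a negative tuple for the sum. This gives the inequality $\ge$. For the other inequality it suffices to prove
\begin{equation}\label{3.1}
\nu_0(X_1\#X_2)\le\nu(X_1)+\nu(X_2),
\end{equation}
since we may then replace $X_1$ by $X_1\#\,l\CPb$. Let $x$ be a negative $k$-tuple in $\pi_2(X_1\#X_2)$, with $k\ge1$ and Gram matrix $\Gamma$.

\smallskip
{\it Step 1: separating the two factors.} By Lemma \ref{standard} (i),
$$x_i=\sum_{w\in\Omega}w\,(u_{i,w}+v_{i,w}),\qquad u_{i,w}\in\pi_2(X_1),\quad v_{i,w}\in\pi_2(X_2),$$
for a finite set $\Omega\subset G*H$. We may assume that $\Omega$ contains $1$ and contains all initial segments of its elements, written as reduced words in $G$ and $H$. Put $d=k|\Omega|$. Let $\Gamma_1$ and $\Gamma_2$ be the Gram matrices of the $d$-tuples $u$ and $v$. Their entries lie in $\Z G$ and $\Z H$ respectively. If $V$ is a unitary representation of $G*H$ and $\xi\in V^k$, then
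\begin{equation}\label{3.2}
\langle\Gamma\xi,\xi\rangle=\langle\Gamma_1\eta,\eta\rangle+\langle\Gamma_2\eta,\eta\rangle,\qquad\text{where }\eta_{i,w}=w^{-1}\xi_i.
\end{equation}

For a unitary representation $V$ of $G$, call $\eta\in V^d$ \emph{$G$-admissible} if
$$\eta_{i,wg}=g^{-1}\eta_{i,w}\quad\text{whenever }g\in G\text{ and }w,wg\in\Omega.$$
Define $H$-admissible vectors in the same way. Suppose $V$ is a representation of $G*H$ and $\eta$ is admissible in both senses. By induction on word length, $\eta_{i,w}=w^{-1}\eta_{i,1}$. So (\ref{3.2}) gives
\begin{equation}\label{3.3}
\langle\Gamma_1\eta,\eta\rangle+\langle\Gamma_2\eta,\eta\rangle<0\quad\text{if }\eta\ne0.
\end{equation}

A $G$-admissible vector is freely determined by its entries at one element of $\Omega$ in each coset $wG$ that meets $\Omega$. Let $n_1$ be $k$ times the number of these cosets. Then there is a $d\times n_1$ matrix $E_1$ over $\Z G$ which, for every $V$, maps $V^{n_1}$ bijectively onto the $G$-admissible vectors. Define $n_2$ and $E_2$ in the same way for $H$. The elements of $\Omega$ are the edges of a finite subtree of the Bass--Serre tree, and the cosets just counted are its vertices. A finite tree has one more vertex than it has edges, so
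\begin{equation}\label{3.4}
n_1+n_2=d+k.
\end{equation}

{\it Step 2: convexity.} For $\eta\in V^d$, let $M(\eta)$ be the real symmetric $d\times d$ matrix of inner products of its entries. Define
$$\begin{aligned}
C_1&=\{(M(\eta),\ \langle\Gamma_1\eta,\eta\rangle)\ |\ \eta\text{ is a $G$-admissible unit vector}\},\\
C_2&=\{(M(\eta),-\langle\Gamma_2\eta,\eta\rangle)\ |\ \eta\text{ is an $H$-admissible unit vector}\}.
\end{aligned}$$
Here $V$ runs over the unitary representations of $G$ in the first line and of $H$ in the second. Admissibility means that the state of $\eta$ vanishes on finitely many matrices of the form $a^*a$. So by Lemma \ref{states} (2), $C_1$ and $C_2$ are compact convex subsets of a finite-dimensional space.

We claim that $C_1$ is disjoint from $C_2^+=\{(M,t+\tau)\ |\ (M,t)\in C_2,\ \tau\ge0\}$. Otherwise there are representations $V_1$ of $G$ and $V_2$ of $H$, and admissible unit vectors $\eta^1$ and $\eta^2$, such that
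$$M(\eta^1)=M(\eta^2),\qquad\langle\Gamma_1\eta^1,\eta^1\rangle+\langle\Gamma_2\eta^2,\eta^2\rangle\ge0.$$
We may take $V_1$ and $V_2$ separable, and after adding trivial summands, infinite-dimensional. Since $M(\eta^1)=M(\eta^2)$, some linear isometry from $V_1$ onto $V_2$ carries $\eta^1$ to $\eta^2$. It makes $V_1$ a representation of $G*H$ in which $\eta^1$ is admissible in both senses. This contradicts (\ref{3.3}).

Hence some affine function $\tr(QM)+\theta t+\theta'$, with $Q$ real symmetric, is negative on $C_1$ and positive on $C_2^+$. Since $\tr M=1$ on both sets, we may absorb $\theta'$ into $Q$. Positivity on $C_2^+$ forces $\theta\ge0$. By compactness we may increase $\theta$ slightly, and after rescaling we have $\theta=1$. Now $\tr(QM(\eta))=\langle Q\eta,\eta\rangle$. Therefore
$$\langle(\Gamma_1+Q)\eta,\eta\rangle<0\qquad\text{and}\qquad\langle(\Gamma_2-Q)\eta,\eta\rangle<0$$
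for $G$-admissible and $H$-admissible unit vectors respectively.

\smallskip
{\it Step 3: counting.} Write $Q=A_2^*A_2-A_1^*A_1$, where $A_j$ is a real matrix with $a_j$ rows and $a_1+a_2\le d$. For $j=1,2$ and the corresponding admissible unit vectors, we get
$$\langle(\Gamma_j-A_j^*A_j)\eta,\eta\rangle<0.$$
By compactness, this remains true when the $A_j$ are replaced by nearby rational matrices. Let $f$ be the $a_1$-tuple of generators of the summands $\CPb$ in $X_1\#\,a_1\CPb$. The $n_1$-tuple $E_1^*(u+A_1^*f)$ has Gram matrix $E_1^*(\Gamma_1-A_1^*A_1)E_1$, which is negative. So $n_1\le\nu(X_1)+a_1$. In the same way $n_2\le\nu(X_2)+a_2$. By (\ref{3.4}),
$$d+k\le\nu(X_1)+\nu(X_2)+d,$$
which proves (\ref{3.1}).
\end{proof}

\begin{proposition}\label{betti}
Suppose $\beta_4(G)=0$. Let $V\ne0$ be a finite-dimensional unitary representation, and put $h^i=\dim H^i(G;V)$. Then
$$p(G)\ge 2\,(h^0-h^1+h^2)/\dim V.$$
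\end{proposition}

\begin{proof}
Let $X$ be closed with $\pi_1(X)=G$. The cup product form on $H^2(X;V)$ is nonsingular and has signature $\sigma(X)\dim V$. For smooth $X$ this follows from the Atiyah--Singer index theorem, and the general case reduces to the smooth one by Lemma \ref{standard} (ii). Let $b$ be the negative index of this form. Poincar\'e duality gives
$$(\chi(X)-\sigma(X))\dim V=2(h^0-h^1+b).$$
The space $H^2(G;V)$ injects into $H^2(X;V)$. It is isotropic because $\beta_4(G)=0$. Hence $b\ge h^2$.
\end{proof}

\section{Proofs of theorems}\label{proofs}

\subsection{The formula for $p(G,\alpha)$ and its additivity}

\begin{proof}[Proof of Theorem \ref{main1}]
Proposition \ref{invariant} gives the inequality $\ge$. By Lemma \ref{nu}, for large $l$ the manifold $X'=X\#\,l(S^2\times S^2)$ has $\nu_0(X')=\nu(X)+l$. Proposition \ref{split} gives
$$X'\#nP\cong Y\#(\nu(X)+l)(S^2\times S^2).$$
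The summands added and removed are simply connected, so $Y$ represents $(G,\alpha)$. A summand $P$ does not change $\chi-\sigma$, and a summand $S^2\times S^2$ increases it by $2$. Thus
$$\chi(Y)-\sigma(Y)=\chi(X)-\sigma(X)-2\nu(X).$$
If $X$ is spin, take $P$ with form $E_8$. Then $X'\#nP$ is spin, and so is $Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $X_1$ and $X_2$ represent $(G,\alpha)$ and $(H,\alpha')$. Then $X_1\#X_2$ represents $(G*H,\alpha+\alpha')$. By Proposition \ref{additive},
$$\Phi(X_1\#X_2)=\Phi(X_1)+\Phi(X_2)-2.$$
Theorem \ref{main1} now gives the second assertion. The first follows from (\ref{1.1}), since $H_4(G*H)=H_4(G)\oplus H_4(H)$.
\end{proof}

\subsection{$p(G,0)$ and the unitary deficiency}

Take a presentation $G=F_n/R$ with relators $r_1,\dots,r_m$, and let $K$ be its 2-complex. Thicken $K$ to a spin 5-dimensional handlebody $W$, and put $X=\partial W$. Then $X$ is spin, represents $(G,0)$, and has $\sigma(X)=0$ and $\chi(X)=2-2n+2m$. So Theorem \ref{main1} says that
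\begin{equation}\label{4.1}
p(G,0)=2-2\,(n-m+\nu(X)),
\end{equation}
and that this value is attained by a spin manifold.

Let $S_1,\dots,S_m\subset X$ be the belt spheres of the 2-handles. They are disjoint and have trivial normal bundles, so $\lambda(S_i,S_j)=0$ for all $i$ and $j$. The manifold $W$ is obtained from $X\times[0,1]$ by attaching handles of index at least $3$, with the 3-handles attached along the $S_j$. Hence $\pi_2(X)$ maps onto $\pi_2(W)=\pi_2(K)\subset(\Z G)^m$. This map sends $x$ to the row
$$z(x)=(\lambda(x,S_1),\dots,\lambda(x,S_m)).$$
Since $R_{ab}=(\Z G)^m/\pi_2(K)$, a $G$-homomorphism $R_{ab}\to V$ is the same thing as a vector $\varphi\in V^m$ with $z(x)\varphi=0$ for all $x\in\pi_2(X)$. The entries of $\varphi$ are the values on the relators.

We also note that adding $k$ free generators which map to $1\in G$ replaces $R_{ab}$ by $R_{ab}\oplus(\Z G)^k$.

\begin{lemma}\label{injective}
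Let $x$ be a negative $k$-tuple in $\pi_2(X)$, and let $Z$ be the $k\times m$ matrix with rows $z(x_i)$. Then $Z^*:V^k\to V^m$ is injective for every unitary representation $V$.
\end{lemma}

\begin{proof}
Make $V$ a right module by $\xi\cdot a=\bar a\xi$. The intersection pairing on $H_2(X;V)$ satisfies $(\xi\otimes x)\cdot(\eta\otimes y)=\langle\lambda(x,y)\eta,\xi\rangle$. So for $0\ne\xi\in V^k$, the class $\omega=\sum\xi_i\otimes x_i$ has $\omega\cdot\omega<0$. Its image in $H_2(W;V)=H_2(K;V)\subset V^m$ is $Z^*\xi$. If this image were zero, then $\omega$ would come from $H_3(W,X;V)$. It would then have the form $\sum\eta_j\otimes S_j$, which gives $\omega\cdot\omega=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
We first show that $p(G,0)\ge2-2\udef(G)$. Adding a trivial relator replaces $X$ by $X\#(S^2\times S^2)$. So by Lemma \ref{nu} we may choose the presentation so that $\nu_0(X)=\nu(X)$. Call this number $k$, and let $Z$ be as in Lemma \ref{injective}. Add $k$ free generators $y_1,\dots,y_k$ mapping to $1$, and consider the $m$ elements
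$$r_j+\sum_{i=1}^k\overline{Z_{ij}}\,y_i\ \in\ R_{ab}\oplus(\Z G)^k,\qquad 1\le j\le m.$$
A homomorphism from this module to $V$ is a pair $(\varphi,\psi)\in V^m\oplus V^k$, and it satisfies $Z\varphi=0$. If it vanishes on our $m$ elements, then $\varphi+Z^*\psi=0$. Hence $ZZ^*\psi=0$, so $Z^*\psi=0$. Thus $\varphi=0$, and $\psi=0$ by Lemma \ref{injective}. The $m$ elements therefore generate unitarily, and $\udef(G)\ge n+k-m$. The inequality follows from (\ref{4.1}).

Conversely, suppose that $r_1,\dots,r_t\in R$ generate $R_{ab}$ unitarily. Extend them by $k\ge1$ further relators to a presentation of $G$, so that $m=t+k$. Let $b(x)$ be the row formed by the last $k$ entries of $z(x)$. If $\xi\in V^k$ satisfies $b(x)\xi=0$ for all $x\in\pi_2(X)$, then $(0,\xi)\in V^m$ is a homomorphism vanishing on $r_1,\dots,r_t$. So $\xi=0$.

This says that no state vanishes on all the matrices $b(x)^*b(x)$. By the compactness in Lemma \ref{states} (2), finitely many of them already have this property. So there is a tuple $x$ such that the matrix $B$ with rows $b(x_i)$ has $B^*B$ positive.

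Put $x'=B^*x$, and let $\Gamma'$ be its Gram matrix. Let $S=(S_{t+1},\dots,S_m)$. The matrix of intersections of $x'$ with $S$ is $B^*B$. So for an integer $L$, the $k$-tuple $x'-LS$ has Gram matrix $\Gamma'-2LB^*B$. By Lemma \ref{states} (1) and (3), this is negative for large $L$. Hence $\nu(X)\ge k$, and (\ref{4.1}) gives $p(G,0)\le2-2(n-t)$.
\end{proof}

\subsection{Computations}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $C_2\to C_1\to C_0\to\Z\to0$ be exact, with $C_i$ a free $\Z G$-module of finite rank $f_i$. (These are the partial resolutions studied by Swan \cite{Sw}.) By Schanuel's lemma,
$$R_{ab}\oplus C_1\oplus\Z G\ \cong\ \ker(C_1\to C_0)\oplus(\Z G)^n\oplus C_0.$$
The left side is a relation module on $n+f_1+1$ generators. The right side is generated by $f_2+n+f_0$ elements. So Theorem \ref{main3} gives
\begin{equation}\label{4.2}
p(G)\le2(f_0-f_1+f_2).
\end{equation}

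(1) There is a finite free resolution of length at most $2$, so (\ref{4.2}) gives $p(G)\le2\chi(G)$. Theorem 1.0 (2) gives the reverse inequality.

(2) Take a finite free resolution of length $3$, with ranks $1,d_1,d_2,d_3$. Duality gives $\chi(G)=0$, that is, $d_3-d_2+d_1=1$. The dual complex, twisted by the orientation character, is a free resolution of $\Z$ with ranks $d_3,d_2,d_1,1$. So (\ref{4.2}) gives $p(G)\le2$. For the reverse inequality, let $V$ be the one-dimensional orientation representation. Then $h^0-h^1+h^2=h^3=1$, and Proposition \ref{betti} applies.

(3) Let $D$ be the $m\times n$ Fox matrix of a presentation with relators $r_1,\dots,r_m$. Since $H^2(G;V)=0$, every homomorphism $\varphi:R_{ab}\to V$ has the form $\varphi=D\eta$ with $\eta\in V^n$. If $\varphi$ vanishes on the $n$ elements $\sum_j\overline{D_{ji}}\,r_j$, then $D^*D\eta=0$, and so $\varphi=0$. Thus $\udef(G)\ge0$. By Theorem \ref{main3} there is a closed spin manifold $Y$ with group $G$ and $\chi(Y)-\sigma(Y)\le2$. Since $\beta_1(G)=0$, we have $\chi(Y)-\sigma(Y)=2+2b^-(Y)$. So $Y$ is positive definite.

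Bader and Sauer \cite{BS} prove that $H^j(SL_n(\Z);V)=0$ for $j\le n-2$ when the unitary representation $V$ has no nonzero invariant vectors. For $n\ge4$, the group $SL_n(\Z)$ is perfect and has finite Schur multiplier \cite{Mi,vdK}. Hence $H^1$ and $H^2$ vanish for all unitary representations. By Shapiro's lemma the same holds for subgroups of finite index.
\end{proof}

Finally, we show that $p$ can exceed all the bounds of Proposition \ref{betti} by an arbitrarily large amount.

\begin{example}\label{example}
Let $z$ be an involution in the alternating group $A_4$, and let
$$G=\langle A_4,a,b\ |\ [a,z]=[b,z]=1\rangle.$$
This group is virtually free, so $\beta_4(G)=0$. For a finite-dimensional unitary representation $V$, the Mayer--Vietoris sequence gives $h^2=0$ and
$$h^0-h^1=\dim V^{A_4}-2\dim V^{z}.$$
On the real irreducible representations of $A_4$, of dimensions $1$, $2$ and $3$, the right side equals $-1$, $-4$ and $-2$. So $(h^0-h^1+h^2)/\dim V\le-2/3$. Equality holds for the 3-dimensional representation with $a$ and $b$ acting trivially. Since $p(G)$ is even, Proposition \ref{betti} gives $p(G)\ge0$.

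Let $G_n$ be the free product of $n$ copies of $G$. By Theorem \ref{main2},
$$p(G_n)\ge2-2n.$$
On the other hand, every finite-dimensional unitary representation of $G_n$ has $(h^0-h^1+h^2)/\dim V\le-\frac23n-(n-1)$. So Proposition \ref{betti}, applied directly to $G_n$, gives no more than $p(G_n)\ge2-\frac{10}{3}n$.
\end{example}

\end{document}
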